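\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\EE}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Coboundary expansion of matroids from log-concavity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The independent sets of a matroid form a simplicial complex with no reduced cohomology below its top dimension. Coboundary expansion is the quantitative form of such a vanishing statement. It was known for matroids whose automorphism group is transitive on bases, while for general matroids only spectral expansion was known.

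We prove that every matroid is a coboundary expander. The expansion in degree $k$ is at least $2^{-6(k+2)^2}$, whatever the rank and the size of the matroid. This holds over every abelian group, and over every group when $k=1$. As the rank grows the lower bound tends to $1$, which is optimal. We also prove coboundary expansion for all geometric lattices, with a constant that depends only on the rank.

The proof follows the cone method for strongly symmetric complexes. We average over a random basis in place of a random automorphism, and use log-concavity to build cones that avoid all faces of unusually small weight.
\end{abstract}

\section{Introduction}

Coboundary expansion was introduced by Linial, Meshulam and Wallach \cite{LM,MW} and by Gromov \cite{Grom}. It is the analogue of edge expansion for simplicial complexes, and it controls the homology of random subcomplexes, topological overlap and the stability of coverings \cite{DM}. Above degree $0$ it does not follow from a spectral gap \cite{GW}. The standard way to prove it is to construct one cone and average it over a large symmetry group, as in the work of Kaufman and Oppenheim \cite{KO}.

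Matroids show the limits of this method. Lubotzky, Meshulam and Mozes \cite{LMM} proved that a matroid is a coboundary expander if its automorphism group is transitive on bases. Later Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV} proved that \emph{every} matroid is a spectral expander, and deduced the Mihail--Vazirani conjecture for matroids. This leaves the question whether every matroid is a coboundary expander. To our knowledge it was open in every degree $k\ge1$, even over $\mathbb F_2$ and with a constant allowed to depend on the rank. We answer it.

\begin{theorem}[Informal, see Theorems \ref{main thm} and \ref{large rank thm}]
Every matroid is a coboundary expander. Its expansion in degree $k$ is bounded from below in terms of $k$ alone, and is at least $1-o(1)$ as the rank tends to infinity.
\end{theorem}

\paragraph*{Cones without a symmetry group.}
It is easy to find a small cone in a matroid: fix a basis $B$ and fill each face $\sigma$ inside $\sigma\cup B$. If a group is transitive on bases, the translates of this cone use every face roughly in proportion to its weight. Without a group one can still choose $B$ at random, but a face of tiny weight may then be used very often (Example \ref{light example}). We therefore allow an element to be added to a face only when the two are not too negatively correlated. The main step is to prove that the faces obtained in this way still form a highly connected complex.

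\paragraph*{Partial cones in large rank.}
When the rank is large, a random element is nearly uncorrelated with any fixed face. We cone off only the faces for which this holds, and absorb the error by working with a cochain of minimal weight. This gives the optimal constant.

\subsection{Matroids and their complexes}

A \emph{weighted complex} is a finite simplicial complex $X$ whose maximal faces all have the same size $r$, with a probability measure that is positive on each maximal face. We write $X(k)$ for the faces of size $k+1$, so $X(-1)=\{\emptyset\}$. The \emph{weight} of $\sigma\in X(k)$ is
$$w(\sigma)=\Pr[\,\sigma\text{ is contained in a random maximal face}\,]\Big/\binom{r}{k+1}.$$
For the uniform measure these are the weights of \cite{LMM,KO}.

A matroid $M$ of rank $r$ gives two weighted complexes.
\begin{enumerate}
\item The \emph{independence complex} $X(M)$ consists of the independent sets. Unless stated otherwise, the measure on bases is uniform.
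\item The \emph{order complex} $\Delta(M)$ of the geometric lattice of $M$ consists of the chains of flats with ranks in $\{1,\dots,r-1\}$. A random maximal chain is $(\spn(x_1,\dots,x_i))_{1\le i<r}$, where $(x_1,\dots,x_r)$ is a uniformly random ordered basis. If the automorphisms of $M$ are transitive on maximal chains, this measure is uniform.
\end{enumerate}

\subsection{Coboundary expansion}

Throughout the paper $\Gamma$ is an abelian group, or an arbitrary group if $k=1$. For abelian $\Gamma$, a $k$-cochain is an alternating $\Gamma$-valued function on ordered $k$-faces, and
$$d\phi(v_0,\dots,v_{k+1})=\sum_i(-1)^i\phi(v_0,\dots,\widehat{v_i},\dots,v_{k+1}).$$
For general $\Gamma$, a $1$-cochain satisfies $\phi(v,u)=\phi(u,v)^{-1}$, and we set $d\psi(u,v)=\psi(u)^{-1}\psi(v)$ and $d\phi(u,v,x)=\phi(u,v)\phi(v,x)\phi(x,u)$.

Let $w(\phi)$ be the total weight of the faces on which $\phi$ is non-trivial. Let $\dist(\phi,B^k)$ be the minimum, over $(k-1)$-cochains $\psi$, of the total weight of the faces on which $\phi\ne d\psi$.

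\begin{definition}[Coboundary expansion]
$\Exp^k_b(X,\Gamma)$ is the supremum of the numbers $\varepsilon$ such that $w(d\phi)\ge\varepsilon\dist(\phi,B^k)$ for all $k$-cochains $\phi$.
\end{definition}

\subsection{Cones and strong symmetry}

Kaufman and Oppenheim \cite{KO} bound $\Exp^k_b$ for a complex with a group that is transitive on maximal faces. They build a cone function by filling cycles one dimension at a time, and show that its average over the group loads each face by a bounded multiple of its weight. The method goes back to Gromov's random cones \cite{Grom} and to \cite{LMM}; see also Kozlov and Meshulam \cite{KM}. Besides basis-transitive matroids, where the bound of \cite{LMM} depends on the rank, it has been applied to homogeneous geometric lattices \cite{KM,DD} and to links of coset complexes \cite{KO,OV}. Dikstein and Dinur \cite[Section 1.3]{DD} ask whether the bounds for such symmetric complexes can be made independent of the dimension, and which complexes have expansion that does not decay with $k$.

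The following example shows what goes wrong without symmetry.

\begin{example}\label{light example}
Let $M$ have rank $2$ and parallel classes $\{a\}$, $\{b\}$ and $\{x_1,\dots,x_N\}$. Then $w(a)=w(b)>\frac14$, while $w(\{a,b\})=\frac1{2N+1}$. Choose a random apex according to $w$ and join it by an edge to each of its neighbours. The load on $\{a,b\}$ exceeds its weight by a factor of order $N$. Thus a good cone has to treat $a$ and $b$ as if they were parallel.
\end{example}

\subsection{Local spectral expansion of matroids}

\begin{definition}[Log-concave measure]
A positive probability measure on the bases of $M$ is \emph{log-concave} if the following holds for every independent $S$ with $|S|\le r-2$. Consider the symmetric matrix, indexed by the elements outside $S$, with zero diagonal and with $(a,b)$ entry equal to the probability that a random basis contains $S\cup\{a,b\}$. This matrix has at most one positive eigenvalue.
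\end{definition}

The only deep result we use is the following.

\begin{theorem}[\cite{ALOV,BH}]\label{ALOV thm}
The uniform measure on the bases of any matroid is log-concave.
\end{theorem}

By the same works, matroids with log-concave measures are exactly the one-sided $0$-local spectral expanders. The local-to-global criteria of \cite{EK,DD} do not settle our question. They deduce expansion in degree $k$ from expansion of the vertex links in the same degree, and they do not apply in rank $k+2$, where such an induction would have to start.

\subsection{New coboundary expanders}

\begin{theorem}[First Main Theorem -- all matroids]\label{main thm}
Let $M$ be a matroid of rank $r$ with a log-concave measure on its bases, for instance the uniform one. For every $0\le k\le r-2$,
$$\Exp^k_b(X(M),\Gamma)\ge 2^{-6(k+2)^2}.$$
\end{theorem}

In other words, one-sided $\lambda$-local spectral expansion implies coboundary expansion when $\lambda=0$. This fails for every $\lambda>0$, since Ramanujan complexes may have non-zero first cohomology over $\mathbb F_2$ \cite{KKL}.

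\begin{theorem}[Second Main Theorem -- the optimal constant in large rank]\label{large rank thm}
Under the assumptions of Theorem \ref{main thm},
$$\Exp^k_b(X(M),\Gamma)\ge 1-\frac{2^k(k+2)^2}{\sqrt{r-k-1}}.$$
If the measure is uniform and $M$ is balanced in the sense of \cite{FM}, for instance graphic or regular, then $\Exp^k_b(X(M),\Gamma)\ge\frac{r-2k-2}{r-k-1}$.
\end{theorem}

The constant $1$ cannot be increased: the simplex on $r$ vertices has expansion $\frac r{r-k-1}$ over $\mathbb F_2$ when $k+2$ divides $r$ \cite{MW}. Theorems \ref{main thm} and \ref{large rank thm} answer, for matroids, the two questions from \cite{DD} mentioned above.

\begin{theorem}[All geometric lattices]\label{lattice thm}
For every matroid $M$ of rank $r$ and every $0\le k\le r-3$, we have $\Exp^k_b(\Delta(M),\Gamma)\ge 2^{-8r^2}$.
\end{theorem}

\begin{remark}
Some decay with $k$ is needed in Theorem \ref{main thm}: Wagner and Wild showed that complete multipartite complexes can have exponentially small expansion in the top degree (see \cite{Wild}). We do not know whether the exponent can be made linear in $k$. We also do not know whether the dependence on $r$ in Theorem \ref{lattice thm} can be removed, as it can for homogeneous lattices \cite{DD}.
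\end{remark}

\subsection{Organization of the paper}

Section \ref{notation sec} fixes notation. Section \ref{carrier sec} gives the form of the cone argument that we need. Section \ref{density sec} derives inequalities from log-concavity, and Section \ref{connectivity sec} uses them to show that the admissible faces form highly connected complexes. Theorems \ref{main thm} and \ref{lattice thm} are proved in Section \ref{new sec}, and Theorem \ref{large rank thm} in Section \ref{large rank sec}.

\section{Definitions and notations}\label{notation sec}

Let $X$ be a weighted complex. List a random maximal face in a uniformly random order. For a tuple $S$ of at most $r$ vertices, let $P(S)$ be the probability that the list begins with $S$. This number does not depend on the order of $S$, and it is positive exactly when the entries of $S$ are distinct and form a face. We use the same letter for such a tuple and for its set of entries, so $w(S)=|S|!\,P(S)$. We write $S+v$ and $S-v$ for adding and removing an entry. A \emph{random ordered face} of size $s$ is an $s$-tuple with law $P$.

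For a face $S$ with $|S|<r$ and a vertex $v$, put
$$\mu_S(v)=\frac{P(S+v)}{P(S)},\qquad \mu=\mu_\emptyset,\qquad D_S(v)=\frac{\mu_S(v)}{\mu(v)}.$$
Thus $\mu_S$ is a probability measure whose support $V_S$ is the vertex set of the link of $S$, and $D_S$ is its \emph{density}. For $|S|\le r-2$ and $a,b\in V_S$, put
$$c_S(a,b)=\frac{P(S+a+b)P(S)}{P(S+a)P(S+b)}.$$
This function is symmetric, vanishes for $a=b$, and satisfies
\begin{equation}\label{step eq}
D_{S+a}(b)=c_S(a,b)\,D_S(b).
\end{equation}

A complex is $(-1)$-connected if it has a vertex, and every complex is $j$-connected for $j\le-2$. We use two standard facts (see \cite{Bj}). Suspension raises connectivity by one. The union of two $j$-connected complexes along a $(j-1)$-connected subcomplex is $j$-connected; we call this the \emph{gluing lemma}. The subcomplex of $L$ induced on a set $A$ is denoted $L|_A$.

\section{Random carriers as a bound on coboundary expansion}\label{carrier sec}

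We will not write down cone functions explicitly. It is enough to specify the complexes in which the fillings are chosen.

\begin{definition}[Carrier]
A \emph{$k$-carrier} for $X$ consists of a finite complex $\widehat X$ containing the $k$-skeleton of $X$, a simplicial map $\pi:\widehat X\to X$ that is the identity on this skeleton, and subcomplexes $K(\sigma)\subseteq\widehat X$ for the faces $\sigma$ of $X$ with $-1\le\dim\sigma\le k$, such that:
\begin{enumerate}
\item $\sigma\in K(\sigma)$, and $K(\tau)\subseteq K(\sigma)$ whenever $\tau\subseteq\sigma$.
\item $K(\sigma)$ is $(\dim\sigma)$-connected.
\end{enumerate}
For $\sigma\in X(k)$, let $R(\sigma)$ be the set of faces in $X(k+1)$ that are images of faces of $K(\sigma)$.
\end{definition}

The next theorem is the cone argument of \cite{Grom,LMM,KM,KO}, and of \cite{DD} for non-abelian coefficients. In \cite{KO} the randomness is a group element, and the load $\theta$ is bounded by transitivity.

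\begin{theorem}\label{carrier thm}
Suppose that a random $k$-carrier for $X$ satisfies
\begin{equation}\label{load eq}
\sum_{\sigma\in X(k)}w(\sigma)\Pr[\eta\in R(\sigma)]\le\theta\,w(\eta)\qquad\text{for all }\eta\in X(k+1).
\end{equation}
Then $\Exp^k_b(X,\Gamma)\ge1/\theta$.
\end{theorem}

\begin{proof}
Fix a $k$-cochain $\phi$ and a carrier. We claim that there is $\psi$ such that $\phi(\sigma)=d\psi(\sigma)$ whenever $d\phi$ is trivial on $R(\sigma)$. Choose a vertex $v$ of $K(\emptyset)$.

Suppose that $\Gamma$ is abelian. Put $\Cone(\emptyset)=v$. By induction on the dimension, choose for each oriented face $\sigma$ an integral chain $\Cone(\sigma)$ in $K(\sigma)$ with
$$\partial\Cone(\sigma)=\sigma-\Cone(\partial\sigma).$$
This is possible because the right side is a reduced cycle of dimension $\dim\sigma$ in $K(\sigma)$. Put $\psi(\rho)=\phi(\pi\Cone(\rho))$. Then $\phi(\sigma)-d\psi(\sigma)=d\phi(\pi\Cone(\sigma))$, which proves the claim.

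Suppose that $k=1$ and $\Gamma$ is arbitrary. Pull $\phi$ back to $\widehat X$, with trivial values on the edges collapsed by $\pi$. For a vertex $u$ of $X$, let $\psi(u)$ be the product of $\phi$ along a path from $v$ to $u$ in $K(\{u\})$. For $\sigma=\{u,u'\}$, the two paths and $\sigma$ form a loop in the simply connected complex $K(\sigma)$. If $d\phi$ is trivial on $R(\sigma)$, then the product along this loop is trivial, so $\phi(u,u')=\psi(u)^{-1}\psi(u')$.

By the claim, $\dist(\phi,B^k)\le\sum_{\eta}\sum_\sigma w(\sigma)\mathbf 1[\eta\in R(\sigma)]$, where $\eta$ runs over the support of $d\phi$. Taking expectations gives $\dist(\phi,B^k)\le\theta\,w(d\phi)$.
\end{proof}

\section{Bounding the densities by log-concavity}\label{density sec}

In this section and the next, $M$ is a matroid of rank $r$ with a log-concave measure, $X=X(M)$, and $1\le n\le r$ is fixed.

\begin{lemma}\label{vector lemma}
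Let $S$ be independent with $|S|\le r-2$. There are unit vectors $(u_a)_{a\in V_S}$ in a Euclidean space with $c_S(a,b)=1-\langle u_a,u_b\rangle$ and $\EE_{a\sim\mu_S}u_a=0$. In particular, for $a,b,x\in V_S$,
$$c_S(a,b)\le2\qquad\text{and}\qquad\max\{c_S(x,a),c_S(x,b)\}\ge\tfrac14c_S(a,b).$$
\end{lemma}

\begin{proof}
The matrix $c_S$ is obtained from the matrix in the definition of log-concavity by deleting zero rows and columns and applying a positive diagonal congruence. Hence the self-adjoint operator on $L^2(\mu_S)$ with kernel $c_S$ has at most one positive eigenvalue. It fixes the constant functions, because $\sum_bc_S(a,b)\mu_S(b)=\sum_b\mu_{S+a}(b)=1$. Therefore the kernel $1-c_S$ is positive semidefinite and annihilates the constants. Its diagonal entries are $1$, so it is the Gram matrix of unit vectors with mean zero. Both inequalities follow from $c_S(a,b)=\frac12\|u_a-u_b\|^2$.
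\end{proof}

The bound $c_S\le2$ is the correlation inequality of Huh, Schr\"oter and Wang \cite{HSW}. With \eqref{step eq} it gives
\begin{equation}\label{monotone eq}
D_S(b)\le2^{|S\setminus S'|}D_{S'}(b)\qquad\text{for independent }S\text{ with }|S|<r\text{ and all }S'\subseteq S.
\end{equation}

\begin{definition}[Frame]
A \emph{frame} is a pair $(S,C)$ of disjoint sets such that $S\cup C$ is independent of size $n$ and
$$D_{(S\cup C)-b}(b)\ge\frac{4^{-|S|}}{2n}\qquad\text{for all }b\in C.$$
An ordered face $B=(b_1,\dots,b_n)$ is \emph{good} if $(\emptyset,B)$ is a frame.
\end{definition}

\begin{lemma}\label{good lemma}
A random ordered face of size $n$ is good with probability at least $\frac12$.
\end{lemma}

\begin{proof}
Given the other entries, $b_i$ has density $D_{B-b_i}$ with respect to $\mu$. So the probability that $D_{B-b_i}(b_i)<\frac1{2n}$ is at most $\frac1{2n}$. Now sum over $i$.
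\end{proof}

A \emph{random good face} will mean a random ordered face of size $n$ conditioned to be good.

The next lemma is a quantitative Steinitz exchange. Its proof imitates partial pivoting in Gaussian elimination. A different approximate exchange property of log-concave measures appears in \cite{ALOVV}.

\begin{lemma}[Exchange]\label{exchange lemma}
Let $(S,C)$ be a frame with $C\neq\emptyset$ and let $x\in V_S$. Then $(S+x,C-b)$ is a frame for some $b\in C$.
\end{lemma}

\begin{proof}
If $x\in C$, take $b=x$. Otherwise choose $b\in C$ maximizing $\mu(b)\,P((S\cup C)-b+x)$. The maximum is positive, since $S+x$ can be extended by elements of $C$ to an independent set of size $n$.

Let $b'\in C-b$ and $T=(S\cup C)-b-b'$. Then $|T|=n-2$ and $b,b',x\in V_T$. By the choice of $b$,
$$\mu(b)P(T+x+b')\ge\mu(b')P(T+x+b),$$
which says that $D_{T+x}(b')\ge D_{T+x}(b)$. By \eqref{step eq} and Lemma \ref{vector lemma},
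\begin{align*}
D_{T+x}(b')&=\max\{c_T(x,b')D_T(b'),\ c_T(x,b)D_T(b)\}\\
&\ge\tfrac14\,c_T(b,b')\min\{D_T(b'),D_T(b)\}\\
&=\tfrac14\min\{D_{T+b}(b'),D_{T+b'}(b)\}\ \ge\ \frac{4^{-|S|-1}}{2n}.
\end{align*}
This is the frame condition for $b'$ in $(S+x,C-b)$.
\end{proof}

\section{Connectivity of the complexes of admissible sets}\label{connectivity sec}

We now define the faces that our cones may use.

\begin{definition}[Admissible set]
Let $S$ be independent with $|S|\le n$. A vertex $b$ is \emph{free over $S$} if $|S|<n$ and $D_{S'}(b)\ge2^{-4n}$ for every $S'\subseteq S$. A set $G$ is \emph{admissible over $S$} if it has an ordering $g_1,\dots,g_j$ in which each $g_i$ is free over $S+g_1+\dots+g_{i-1}$. Let $L(S)$ be the family of sets that are admissible over $S$, including the empty set.
\end{definition}

\begin{observation}\label{admissible obs}
The following hold.
\begin{enumerate}
\item If $G\in L(S)$, then $G$ is disjoint from $S$, the set $S\cup G$ is independent of size at most $n$, and
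$P(S\cup G)\ge2^{-4n|G|}P(S)\prod_{g\in G}\mu(g)$.
\item $L(S)$ is a simplicial complex, and $L(S)\subseteq L(S')$ for $S'\subseteq S$.
\item If $G\in L(S)$ and $G'\in L(S\cup G)$, then $G\cup G'\in L(S)$.
\item If $(S,C)$ is a frame, then $C\in L(S)$.
\end{enumerate}
\end{observation}

\begin{proof}
For (1), apply $P(S+g)=P(S)D_S(g)\mu(g)$ repeatedly. For (2), a vertex that is free over a set is free over its subsets. For (3), concatenate the orderings. For (4), let $b\in C$ and $S'\subseteq(S\cup C)-b$. By \eqref{monotone eq}, $D_{S'}(b)\ge2^{-(n-1)}4^{-(n-1)}/(2n)\ge2^{-4n}$.
\end{proof}

In the matroid truncated to rank $n$, the link of $S$ is $(n-|S|-2)$-connected. The main result of this section is that the admissible subsets of a good face have the same connectivity.

\begin{theorem}\label{connectivity thm}
If $B$ is good and $S$ is independent with $|S|\le n$, then $L(S)|_B$ is $(n-|S|-2)$-connected.
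\end{theorem}

We need a topological lemma of a standard kind.

\begin{lemma}\label{join lemma}
Let $Z$ be a finite complex and $m\ge1$. For each $\tau\in Z$, including $\emptyset$, let $N(\tau)$ be an $(m-|\tau|-2)$-connected complex whose vertices are disjoint from those of $Z$. Assume that $N(\tau)\subseteq N(\tau')$ for $\tau'\subseteq\tau$. Then the complex
$$\widehat Z=\{\tau\sqcup G:\tau\in Z,\ G\in N(\tau)\}$$
is $(m-2)$-connected.
\end{lemma}

\begin{proof}
Start with the $(m-2)$-connected complex $N(\emptyset)$, and go through the non-empty faces $\tau$ of $Z$ in order of increasing size. At the step for $\tau$, add the join of the full simplex on $\tau$ with $N(\tau)$, which is contractible. By monotonicity it meets the complex built so far exactly in $\partial\tau*N(\tau)$. This is the $(|\tau|-1)$-fold suspension of $N(\tau)$, so it is $(m-3)$-connected. By the gluing lemma, each step preserves $(m-2)$-connectivity.
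\end{proof}

\begin{proof}[Proof of Theorem \ref{connectivity thm}]
We prove the following by induction on $m$:
\begin{quote}
If $(S,C)$ is a frame with $|C|=m$, and $A\supseteq C$, then $L(S)|_A$ is $(m-2)$-connected.
\end{quote}
This implies the theorem, since $|S|$ applications of Lemma \ref{exchange lemma} to $(\emptyset,B)$ give a frame $(S,C)$ with $C\subseteq B$.

For $m=0$ there is nothing to prove. Let $m\ge1$ and $Z=L(S)|_A$. For $\tau\in Z$ put $N(\tau)=L(S\cup\tau)|_C$, regarded as a complex on a disjoint copy of $C$. These complexes decrease with $\tau$ by Observation \ref{admissible obs}(2). By Observation \ref{admissible obs}(4), $N(\emptyset)$ is the full simplex on $C$. For $\tau\ne\emptyset$, Lemma \ref{exchange lemma} gives a frame $(S\cup\tau,C')$ with $C'\subseteq C$ and $|C'|=m-|\tau|<m$. So $N(\tau)$ is $(m-|\tau|-2)$-connected by the induction hypothesis.

By Lemma \ref{join lemma}, $\widehat Z$ is $(m-2)$-connected. By Observation \ref{admissible obs}(3), the rule $\tau\sqcup G\mapsto\tau\cup G$ defines a simplicial map $\widehat Z\to Z$, and this map is the identity on $Z$. Thus $Z$ is a retract of $\widehat Z$, and it is $(m-2)$-connected as well.
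\end{proof}

The threshold $2^{-4n}$ is the same at all levels of this induction. This is the reason for defining admissibility one element at a time and over all subsets.

The last lemma of this section takes the place of transitivity in the bound on the load. For a tuple $B$ and a set of indices $J$, let $B_J$ be the corresponding subtuple.

\begin{lemma}\label{domination lemma}
Let $B$ be a random good face and $J\subseteq\{1,\dots,n\}$. For every ordered face $S$ of size at most $n$ and every $|J|$-tuple $G$ with $G\in L(S)$,
$$P(S)\Pr[B_J=G]\le2^{5n|J|}P(S,G).$$
\end{lemma}

\begin{proof}
Let $j=|J|$. The case $j=0$ is trivial. For $j\ge1$, Lemma \ref{good lemma} and \eqref{monotone eq} with $S'=\emptyset$ give
$$\Pr[B_J=G]\le2P(G)\le2^{1+\binom j2}\prod_{g\in G}\mu(g)\le2^{nj}\prod_{g\in G}\mu(g).$$
Now use Observation \ref{admissible obs}(1).
\end{proof}

\section{New coboundary expanders}\label{new sec}

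\subsection{New coboundary expanders arising from independent sets}

\begin{proof}[Proof of Theorem \ref{main thm}]
Let $n=k+2$ and let $B$ be a random good face. For a face $\sigma$ of dimension at most $k$, put
$$K(\sigma)=\{\tau\sqcup G:\tau\subseteq\sigma,\ G\in L(\tau)|_B\},$$
where $G$ is taken in a disjoint copy of $B$. Let $\widehat X$ be the union of these complexes, and let $\pi(\tau\sqcup G)=\tau\cup G$. By Theorem \ref{connectivity thm} and Lemma \ref{join lemma}, each $K(\sigma)$ is $(n-2)$-connected. So we have a random $k$-carrier.

To bound the load, fix $\eta\in X(k+1)$ and let $x$ be a random ordered face of size $n-1$, independent of $B$. The left side of \eqref{load eq} is $\Pr[\eta\in R(x)]$. If $\eta\in R(x)$, then there are $I\subseteq\{1,\dots,n-1\}$ and $J\subseteq\{1,\dots,n\}$ with $|I|+|J|=n$ such that $B_J\in L(x_I)$ and $(x_I,B_J)$ is an ordering of $\eta$. The tuple $x_I$ has law $P$. So by Lemma \ref{domination lemma}, for each pair $(I,J)$ this event has probability at most $2^{5n^2}n!\,P(\eta)=2^{5n^2}w(\eta)$. There are $\binom{2n-1}n\le2^{n^2}$ pairs. Thus \eqref{load eq} holds with $\theta=2^{6n^2}$, and Theorem \ref{carrier thm} applies.
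\end{proof}

\subsection{New coboundary expanders arising from geometric lattices}

For the order complex we repeat the construction inside every flat. Let $E$ be the ground set. For a flat $F$ of positive rank, apply Sections \ref{density sec} and \ref{connectivity sec} to the restriction $M|F$, with the uniform measure and with $n=\rank F$. Denote the resulting objects by $P^F$ and $L^F$. We will use the following property of the uniform measure.

\begin{observation}\label{markov obs}
Let $(x_1,\dots,x_r)$ be a uniformly random ordered basis of $M$. Given $F=\spn(x_1,\dots,x_s)$ and $x_{s+1},\dots,x_r$, the tuple $(x_1,\dots,x_s)$ is a uniformly random ordered basis of $M|F$.
\end{observation}

\begin{proof}[Proof of Theorem \ref{lattice thm}]
Choose a random good face $B_F$ of $M|F$ for every flat $F$ of positive rank, independently. Each $B_F$ is an ordered basis of $F$.

\textbf{The carrier.} For a chain $\sigma=(F_0<\dots<F_j)$ of flats of positive rank, possibly ending with $E$, let $Z(\sigma)$ be the complex on $B_{F_0}\sqcup\dots\sqcup B_{F_j}$ with faces
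$$G_0\sqcup\dots\sqcup G_j,\qquad G_i\subseteq B_{F_i},\quad G_i\in L^{F_i}(G_0\cup\dots\cup G_{i-1}).$$
Each face is an independent subset of $F_j$, and $Z(\sigma)$ increases with $\sigma$. Apply Lemma \ref{join lemma} to $Z(F_0<\dots<F_{j-1})$, with $N(\tau)=L^{F_j}(\tau)|_{B_{F_j}}$ and $m=\rank F_j$. With Theorem \ref{connectivity thm}, this shows that $Z(\sigma)$ is $(\rank F_j-2)$-connected.

For $\sigma\in\Delta(M)$ of dimension $j\le k$, form a poset from the flats of $\sigma$ and the non-empty faces of $Z(\sigma+E)$ of size at most $r-1$. Flats are ordered by inclusion, and so are faces. A face $T$ is below a flat $F$ if $T$ uses only sets $B_{F'}$ with $F'\subseteq F$. Let $K(\sigma)$ be the complex of chains in this poset. It contains $\sigma$ and increases with $\sigma$. The rule $T\mapsto\spn T$, $F\mapsto F$ preserves order, so it defines a simplicial map $\pi$ from $\bigcup_\sigma K(\sigma)$ to $\Delta(M)$.

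The chains that consist only of faces form the barycentric subdivision of the $(r-2)$-skeleton of $Z(\sigma+E)$, which is $(r-3)$-connected. For $\sigma=\emptyset$ this is all of $K(\sigma)$. Otherwise $K(\sigma)$ is the union of this complex and the cone formed by the chains of elements $\le F_j$. The two meet in the subdivision of $Z(\sigma)$, which is $(j-1)$-connected because $\rank F_j\ge j+1$. Since $j\le r-3$, the gluing lemma shows that $K(\sigma)$ is $j$-connected. So we have a random $k$-carrier.

\textbf{The load.} Sample $\sigma=(F_0<\dots<F_k)$ according to $w$, and condition on the ranks of its flats. Then the $F_i$ are spans of initial segments of a uniformly random ordered basis. Put $F_{k+1}=E$.

A $(k+1)$-face of $K(\sigma)$ consists of a non-empty chain of faces, with largest member $T$, followed by some of the flats $F_i$. Its \emph{pattern} records which positions in $B_{F_0},\dots,B_{F_{k+1}}$ each face uses, and which indices $i$ occur. There are at most $r^2$ positions, so there are at most $2^{r^2}r^r2^r$ patterns.

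Fix a pattern, and let $T^i$ be the tuple of those entries of $T$ that come from $B_{F_0},\dots,B_{F_i}$. We claim that for every tuple $t$,
\begin{equation}\label{lattice eq}
\Pr\big[\,T^i=t\text{ and }T^i\in Z(F_0<\dots<F_i)\ \big|\ F_i,\dots,F_{k+1}\big]\le2^{5r|t|}P^{F_i}(t).
\end{equation}
For $i=0$ this is Lemma \ref{domination lemma} with $S=\emptyset$. Suppose that it holds for $i-1$. We may assume $|T^{i-1}|\le\rank F_{i-1}$, since otherwise the event is empty. By Observation \ref{markov obs}, on tuples of this length the average of $P^{F_{i-1}}$ given $F_i,\dots,F_{k+1}$ is $P^{F_i}$. So the bound for $T^{i-1}$ still holds, with $P^{F_i}$ on the right, when we condition only on $F_i,\dots,F_{k+1}$. Under this conditioning $B_{F_i}$ is independent of the earlier flats and their bases. Lemma \ref{domination lemma} in $M|F_i$ now gives \eqref{lattice eq} for $i$.

Let $F_i$ be the smallest flat in the pattern, with $i=k+1$ if there is none. Then $T=T^i$. Since $P^{F_i}$ is invariant under reordering, we may order $T$ so that the faces in the pattern are initial segments. By \eqref{lattice eq} and Observation \ref{markov obs}, on the event $T\in Z(F_0<\dots<F_i)$ the law of the image chain is at most $2^{5r^2}$ times the law of the spans of the corresponding initial segments of a uniformly random ordered basis. Under the latter law, a given $\eta\in\Delta(M)(k+1)$ has probability at most $\binom{r-1}{k+2}w(\eta)\le2^rw(\eta)$.

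Summing over the patterns and averaging over the ranks, we obtain \eqref{load eq} with
$$\theta=2^{r^2}r^r2^r\cdot2^{5r^2}\cdot2^r\le2^{8r^2}.$$
Theorem \ref{carrier thm} completes the proof.
\end{proof}

\section{Optimal coboundary expansion in large rank}\label{large rank sec}

In a simplex, the cone from one random vertex gives expansion at least $1$ \cite{LM,MW,Grom}. Here we show that this argument survives when the random vertex can be joined only to most faces. Let $X$ be any weighted complex with maximal faces of size $r\ge k+2$, and let $\TV$ denote total variation distance.

\begin{theorem}\label{TV thm}
Suppose that $\TV(\mu_{S+x},\mu_S)\le\varepsilon$ for every face $S$ with $|S|\le k$ and every $x\in V_S$. Then
$$\Exp^k_b(X,\Gamma)\ge1-(k+1)(k+4)2^{k-1}\varepsilon.$$
\end{theorem}

In the next lemma, $q(S,v)$ is the probability that $S$ is joined to the apex $v$.

\begin{lemma}[Partial cones]\label{partial lemma}
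Let $q(S,v)\in[0,1]$ be defined for all vertices $v$ and all faces $S$ of size at most $k+1$, and let it be non-increasing in $S$. Let $\alpha>0$ and $\beta,\gamma\ge0$. Assume that for all $\sigma\in X(k)$, $\rho\in X(k-1)$ and $v$:
\begin{enumerate}
\item $q(\sigma,v)\le\alpha D_\sigma(v)$.
\item $\EE_{u\sim\mu}[1-q(\sigma,u)]\le\beta$.
\item $\EE_{x\sim\mu_\rho}[q(\rho,v)-q(\rho+x,v)]\le\gamma D_\rho(v)$.
\end{enumerate}
Then $\Exp^k_b(X,\Gamma)\ge(1-\beta-(k+1)\gamma)/\alpha$.
\end{lemma}

\begin{proof}
If $D_\rho(v)=0$, then $D_{\rho+x}(v)=0$ for all $x\in V_\rho$, so $q(\rho,v)=0$ by (1) and (3).

Suppose first that $\Gamma$ is abelian. After subtracting a coboundary, we may assume that $w(\phi)=\dist(\phi,B^k)$. Choose $v\sim\mu$ and an independent uniform $t\in(0,1]$, and let $\Lambda=\{S:q(S,v)\ge t\}$. This family is closed under taking subsets. For $\rho\in X(k-1)$, put $\psi(\rho)=\phi(v,\rho)$ if $\rho\in\Lambda$ and $\psi(\rho)=0$ otherwise. Let $\phi'=\phi-d\psi$.

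If $\sigma\in\Lambda$, then $\phi'(\sigma)=d\phi(v,\sigma)$. So $\phi'(\sigma)$ can be non-trivial only in one of three cases:
\begin{itemize}
\item $\sigma\in\Lambda$, and $d\phi(v,\sigma)$ is non-trivial.
\item $\sigma\notin\Lambda$, and $\phi(\sigma)$ is non-trivial.
\item $\sigma\notin\Lambda$, and $\phi(v,\rho)$ is non-trivial for some facet $\rho\in\Lambda$ of $\sigma$.
\end{itemize}
Let $\sigma$ be a random ordered face of size $k+1$, and recall that $P(S)\mu(v)D_S(v)=P(S+v)$. By (1), the first case has probability at most $\alpha w(d\phi)$. By (2), the second has probability at most $\beta w(\phi)$. By (3), each of the $k+1$ facets contributes at most $\gamma w(\phi)$ to the third. By the minimality of $\phi$,
$$w(\phi)\le\EE\,w(\phi')\le\alpha w(d\phi)+(\beta+(k+1)\gamma)\,w(\phi),$$
as required.

For $k=1$ and arbitrary $\Gamma$, replace subtraction of $d\psi$ by $\phi'(u,u')=\psi(u)\phi(u,u')\psi(u')^{-1}$, and replace $0$ by the identity. This operation preserves $w(d\phi)$, and the least weight it can reach is $\dist(\phi,B^1)$. The three cases are unchanged.
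\end{proof}

\begin{proof}[Proof of Theorem \ref{TV thm}]
Put $q(S,v)=\min_{S'\subseteq S}D_{S'}(v)$. It is at most $D_\emptyset(v)=1$, and (1) holds with $\alpha=1$. For (2),
$$\EE_{u\sim\mu}[1-q(\sigma,u)]\le\sum_{S\subseteq\sigma}\EE_{u\sim\mu}(1-D_S(u))_+=\sum_{S\subseteq\sigma}\TV(\mu_S,\mu)\le\sum_{S\subseteq\sigma}|S|\varepsilon=(k+1)2^k\varepsilon.$$
For (3) we may assume $q(\rho,v)>0$. For $S\subseteq\rho$ and $x\in V_\rho$, \eqref{step eq} gives $D_{S+x}(v)\ge c_S(x,v)q(\rho,v)$. Hence
$$q(\rho,v)-q(\rho+x,v)\le q(\rho,v)\sum_{S\subseteq\rho}(1-c_S(x,v))_+.$$
The summand for $S$ takes values in $[0,1]$, and its mean over $x\sim\mu_S$ is $\TV(\mu_{S+v},\mu_S)\le\varepsilon$. So its mean over $x\sim\mu_\rho$ is at most $(1+|\rho\setminus S|)\varepsilon$. Since $q(\rho,v)\le D_\rho(v)$, summing over $S$ gives (3) with $\gamma=(k+2)2^{k-1}\varepsilon$. Now apply Lemma \ref{partial lemma}.
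\end{proof}

\begin{proof}[Proof of Theorem \ref{large rank thm}]
Let $S$ be independent with $|S|\le k$, let $m=r-|S|$, and let $u_a$ be the vectors of Lemma \ref{vector lemma}. Let $\lambda$ be the largest eigenvalue of $\EE_{a\sim\mu_S}[u_au_a^{T}]$, let $e$ be a corresponding unit eigenvector, and put $g(a)=\langle e,u_a\rangle$.

Choose a random basis containing $S$, and list its remaining elements in random order as $y_1,\dots,y_m$. Each $y_i$ has law $\mu_S$, so $\EE g(y_i)^2=\lambda$. For $i\neq j$, the pair $(y_i,y_j)$ has density $1-\langle u_a,u_b\rangle$ with respect to $\mu_S\otimes\mu_S$. Since $g$ has mean zero, $\EE g(y_i)g(y_j)=-\lambda^2$. Therefore
$$0\le\EE\Big(\sum_ig(y_i)\Big)^2=m\lambda-m(m-1)\lambda^2,$$
and $\lambda\le\frac1{m-1}$. By the Cauchy--Schwarz inequality, for $x\in V_S$,
$$\TV(\mu_{S+x},\mu_S)=\tfrac12\,\EE_{a\sim\mu_S}|\langle u_x,u_a\rangle|\le\tfrac12\sqrt\lambda\le\frac1{2\sqrt{r-k-1}}.$$
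Theorem \ref{TV thm} now gives the first assertion, because $(k+1)(k+4)\le4(k+2)^2$.

For the second assertion, put $q(S,v)=(1-\frac{|S|}r)D_S(v)$. This is zero for $v\in S$. For $v\notin S$ it equals $\Pr[v\in B\mid S\subseteq B]/\Pr[v\in B]$, where $B$ is a uniformly random basis. In a balanced matroid, any two distinct elements are negatively correlated in every minor, so $q$ is non-increasing in $S$. We have $\EE_{v\sim\mu}D_\sigma(v)=1$ and $\EE_{x\sim\mu_\rho}D_{\rho+x}(v)=D_\rho(v)$. Thus Lemma \ref{partial lemma} applies with
$$\alpha=\frac{r-k-1}r,\qquad\beta=\frac{k+1}r,\qquad\gamma=\frac1r,$$
and gives the bound $\frac{r-2k-2}{r-k-1}$.
\end{proof}

\end{document}
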